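# The weak null conjecture for semilinear wave systems: counterexamples and a corrected theorem

Claude

*Autonomous unpublished manuscript*

**Abstract.** We disprove the weak null conjecture for systems $\Box u=Q(\partial u,\partial u)$ in three space dimensions. We give an explicit system with polynomial asymptotic flow, and smooth compactly supported data of which every positive multiple leads to blow-up. We then prove global existence under a uniform weak null condition and two additional hypotheses: the data are Gevrey, and the asymptotic flow contracts volume at most exponentially. Neither hypothesis can be omitted. Finally, for semilinear wave–Klein–Gordon systems with smooth data, we replace the null condition by boundedness of the asymptotic flow.

## 1. Introduction

Let $\Box=\partial_t^2-\Delta$ on $\mathbb R^{1+3}$, and let $Q$ be a symmetric bilinear map with constant coefficients. Consider
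$$\Box u=Q(\partial u,\partial u),\qquad u(t,x)\in\mathbb R^N,\tag{1}$$
with Cauchy data $\varepsilon(f_0,f_1)$, where $f_0,f_1\in C_c^\infty$. Write $r=|x|$, $\omega=x/r$, $q=t-r$ and $\hat\omega=(1,-\omega)$.

Hörmander's ansatz $u\approx r^{-1}\mathcal U(s,q,\omega)$, $s=\log r$, gives for $X=\partial_q\mathcal U$ the *asymptotic system* [H]
$$\frac{dX}{ds}=\mathcal B_\omega(X):=\tfrac12Q(\hat\omega X,\hat\omega X).\tag{2}$$
We denote its flow by $\Phi_s$, suppressing $\omega$.

The *null condition* says that $\mathcal B_\omega\equiv0$. The *weak null condition* of Lindblad and Rodnianski [LR1] requires that, for data decaying sufficiently fast in $q$, the asymptotic system have global solutions which grow, with their derivatives, at most exponentially in $s$. The *weak null conjecture* asserts that this implies global existence for small $\varepsilon$. The question was raised in [LR2] and is stated as a conjecture in [DP, Conjecture 1.1] and [Ke1, Conjecture 5.3.2].

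### Previous results

The null condition implies global existence, by Klainerman [Kl] and Christodoulou [C]. Katayama [K] and LeFloch–Ma [LM] extended this to wave–Klein–Gordon systems. The Einstein equations in wave coordinates, which motivated [LM], satisfy only the weak null condition.

Beyond the null condition, global existence is known under additional structure [A, L, LR2, KMS, Ke1]. Keir [Ke2] proved it when the asymptotic solutions are bounded and also stable under decaying perturbations. Under boundedness alone, Oliynyk and Olvera-Santamaría [OO] obtained existence near spatial infinity.

Kadar [Ka] disproved the conjecture for nonlinearities containing *undifferentiated* cubic terms, and restated it for differentiated nonlinearities. That form has remained open, even for (1); see [KMS, OO] and [Y, §1.1].

### New results

**Theorem 1.** *There are a system (1) with $N=15$ and data $f_0,f_1\in C_c^\infty(\mathbb R^3)$ such that:*

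1. *$\Phi_s(X)$ is independent of $\omega$ and is a polynomial in $(s,X)$. In particular the weak null condition holds.*
2. *For every $\varepsilon>0$ the solution blows up in finite time.*

Thus the conjecture fails even when the asymptotic system predicts only powers of $\log t$.

Call $f$ *Gevrey* if $|\partial^\beta f|\le C^{|\beta|+1}(|\beta|!)^\kappa$ for some $C,\kappa$ and all $\beta$.

**Theorem 2.** *Suppose that $\Phi_s$ exists for all $s\ge0$, and that for some $K$ and all $s\ge0$, $X$, $\omega$,*
$$|D\Phi_s(X)|+|D\Phi_s(X)^{-1}|\le Ke^{K|X|s}.\tag{R}$$
*If $f_0,f_1$ are compactly supported and Gevrey, then (1) has a global smooth solution for all sufficiently small $\varepsilon$.*

The bound on $D\Phi_s$ is the weak null condition for first derivatives, in uniform form. Given that bound, the bound on the inverse says only that $\det D\Phi_s$ decays at most exponentially.

Since (2) is quadratic, $\Phi_s(cX)=c\,\Phi_{cs}(X)$ for real $c$. Hence a forward complete flow is complete, and $D\Phi_s(X)^{-1}=D\Phi_s(-\Phi_s(X))$. It follows that (R) holds whenever $|D\Phi_s(X)|\le K(1+|X|s)^K$. In particular (R) holds for the system of Theorem 1, so Theorem 2 is false for $C^\infty$ data. The bound on the inverse cannot be dropped either.

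**Theorem 3.** *There is a system (1) satisfying the weak null condition and $|D\Phi_s(X)|\le Ke^{K|X|s}$, with radial, compactly supported Gevrey data for which the solution blows up in finite time for every sufficiently small $\varepsilon>0$.*

Call the flow *bounded* if $\Phi_s(X)$ is bounded uniformly for $s\ge0$, $|X|\le1$ and $\omega\in S^2$. Then $|\Phi_s(X)|\lesssim|X|$, and (R) follows from Gronwall's inequality.

**Theorem 4.** *Suppose that the flow of (2) is bounded. Consider*
$$\Box u=Q(\partial u,\partial u)+\mathcal F,\qquad \Box v_j+c_j^2v_j=\mathcal G_j,\qquad c_j>0,$$
*where $\mathcal F$ and the finitely many $\mathcal G_j$ are quadratic forms in $(\partial u,v,\partial v)$, and each monomial of $\mathcal F$ contains $v$ or $\partial v$. For any $C_c^\infty$ data multiplied by a sufficiently small $\varepsilon$, the solution is global, and $|\partial u|+|v|+|\partial v|\lesssim\varepsilon/(1+t)$.*

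For semilinear systems, this weakens the null condition of [LM] and removes the stability hypothesis of [Ke2]. Our positive results do not cover quasilinear equations. We also do not determine the critical growth rate, between bounded and polynomial, for $C^\infty$ data.

### The mechanism

The asymptotic system treats each outgoing ray separately. But a wave of angular frequency $\ell$ moves across these rays until times of order about $\ell^2$. Our first system contains a feedback loop, with gain of order $(\log t)^{15}$, which cancels exactly on each ray but not for a wave that crosses rays. It amplifies the harmonic of degree $\ell$ by more than any power of $\ell$.

The loop is modelled on the classical spaces of nilpotent matrices that are not simultaneously triangularizable. A related amplification by a background wave occurs in the plane-wave instability of Anderson and Zbarsky [AZ]. Lemma 5 uses the classical test function method, and Lemma 7 is in the spirit of Hörmander's nonsolvability arguments. The positive results use integration along outgoing rays, as in [LR2, KMS, Ke2].

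We freely use local existence, finite propagation speed, and the fact that a smooth solution of (1) continues as long as $\partial u$ is bounded [H].

## 2. Tools for the counterexamples

In Sections 2–4 the initial time is $t=3$, a dot denotes $\partial_t$, and constants may depend on the fixed number $\varepsilon$. Put $\rho=(t+r)/2$. In the coordinates $(q,\rho)$,
$$r=\rho-\tfrac q2,\qquad \partial_t=\partial_q+\tfrac12\partial_\rho,\qquad \partial_t^2-\partial_r^2=2\partial_q\partial_\rho .$$
Let $Q_0(\phi,\psi)=\dot\phi\dot\psi-\nabla\phi\cdot\nabla\psi$ and $|\partial\phi|^2=\dot\phi^2+|\nabla\phi|^2$.

For $F\in C_c^\infty(\mathbb R)$, the function $\phi_F=r^{-1}(F(t-r)-F(t+r))$ is a smooth free wave with compactly supported data. Fix Gevrey functions $F_a,F_n$ such that

- $F_a$ is supported in $[-5,11]$, and $F_a'=1$ on $[-4,10]$;
- $F_n$ is supported in $[-1,\frac52]$, and $F_n=1$ on $[0,2]$.

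Set $a_0=\varepsilon\phi_{F_a}$, $n=\varepsilon\phi_{F_n}$ and $X_0=r\dot a_0=\varepsilon(F_a'(q)-F_a'(2\rho))$. In the region $\{t\ge3,\ q\le2\}$,
$$\begin{gathered}X_0=0\ \text{ if } q\le-5\text{ or }\rho\le5,\qquad X_0=\varepsilon F_a'(q)\ \text{ if }\rho\ge6,\\ X_0\text{ is independent of }q\text{ for }|q|\le2 .\end{gathered}\tag{3}$$

### 2.1. Global existence forces a polynomial bound

**Lemma 5.** *Let $\mathcal E\ge0$ be smooth and vanish for $q\le0$. Suppose that*
$$\Box m=Q_0(n,p),\qquad \Box p=|\partial m|^2+\mathcal E\tag{4}$$
*has a smooth solution for all $t\ge3$ with zero data. Then for large $T$,*
$$\iint_{0\le q\le1,\ T/4\le t\le4T}\mathcal E\,dx\,dt\lesssim T^7.\tag{5}$$

*Proof.* By finite propagation speed, $m=p=0$ for $q\le0$. For $0\le q\le2$ and large $t$ we have $n=\varepsilon/r$, so $\Box m=\varepsilon r^{-2}\partial_rp$ there.

Choose $0\le\alpha\in C_c^\infty((\frac18,8))$ equal to $1$ on $[\frac14,4]$. Choose $\beta$ smooth and nonincreasing, equal to $1$ on $(-\infty,1]$ and to $0$ on $[2,\infty)$. Put
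$$\zeta=\alpha(t/T)\beta(q),\qquad \Psi(t,r)=\int_0^r \tilde r^2\,\Box(\zeta^6)(t,\tilde r)\,d\tilde r .$$
Then $\Psi=0$ for $q\ge2$. Derivatives of $\zeta^6$ of order at most three are $O(\zeta^3)$, and $\zeta$ is nondecreasing in $r$. Hence $|\partial\Psi|\lesssim T^2\zeta^3$ for $q\ge0$. Integrating by parts with respect to $dx\,dt$,
$$\begin{aligned}\iint\zeta^6(|\partial m|^2+\mathcal E)&=\iint p\,r^{-2}\partial_r\Psi=-\iint\Psi\,r^{-2}\partial_rp\\&=-\varepsilon^{-1}\iint\Psi\,\Box m=\varepsilon^{-1}\iint Q_0(\Psi,m).\end{aligned}$$
The last integrand is supported in a set of volume $O(T^3)$. So the right side is at most $\iint\zeta^6|\partial m|^2+CT^7$. ∎

### 2.2. A seminorm

Let $S$ be large, and put
$$\lambda=S^9,\qquad\theta=S^{-2},\qquad\eta=\lambda\,2^{-S^{3/2}} .$$
For a function $f$ of $q\in[0,1]$, let $\|f\|$ be its $L^1$ norm. Let $Jf(q)=\int_0^qf$ and $I=\lambda J$. With $\pi_j(x)=e^{-x}x^j/j!$, define
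$$M_jf=\lambda\int_0^1\pi_j(\lambda q)f(q)\,dq,\qquad [f]=\sum_{j\ge0}\theta^j|M_jf| .$$
For vector-valued functions we sum $[\cdot]$ and $\|\cdot\|$ over the components. The next lemma says that $I$ and analytic multipliers act almost as scalars in this seminorm.

**Lemma 6.**

(a) $[f]\le\lambda\int_0^1e^{-(1-\theta)\lambda q}|f|\,dq\le\lambda\|f\|$.

(b) $[If-f]\lesssim S^{-2}[f]+\eta\|f\|$.

(c) *If $\varphi$ is holomorphic and $|\varphi|\le1$ on $\{|q|<2\}$, then* $[\varphi f-\varphi(0)f]\lesssim S^{-2}[f]+\eta\|f\|$.

*Proof.* Part (a) follows from $\sum_j\theta^j\pi_j(x)=e^{-(1-\theta)x}$.

For (b), use $\int_x^\infty\pi_j=\sum_{i\le j}\pi_i(x)$ and Fubini's theorem:
$$M_j(If-f)=\sum_{i<j}M_if-\lambda\Big(\int_0^1f\Big)\sum_{i\le j}\pi_i(\lambda).$$
Summing gives $[If-f]\le(1-\theta)^{-1}\big(\theta[f]+\lambda e^{-(1-\theta)\lambda}\|f\|\big)$.

For (c), write $\varphi-\varphi(0)=\sum_{i\ge1}\varphi_iq^i$ with $|\varphi_i|\le2^{-i}$. We have $M_j(q^if)=\lambda^{-i}\frac{(i+j)!}{j!}M_{i+j}f$. If $i+j\le S^{3/2}$, then
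$$\theta^j|M_j(q^if)|\le\big(S^{3/2}/(\lambda\theta)\big)^i\,\theta^{i+j}|M_{i+j}f|,$$
and these terms contribute at most $S^{-11/2}[f]$. For the other terms use $|M_j(q^if)|\le\lambda\|f\|$ and $\sum_{i+j>S^{3/2}}2^{-i}\theta^j\lesssim2^{-S^{3/2}}$. ∎

### 2.3. The growth lemma

A prime now denotes the derivative in a variable $\tau\in[-1,1]$. Let $\Pi$ be a fixed permutation matrix and $\mathbf e$ the first basis vector.

**Lemma 7.** *Let $\mathbf u(\tau,q)$, $f(\tau,q)$, $\mu(\tau)\ge0$ and $d(\tau)$ be smooth and real, and depend on $S$. The following four statements cannot all hold, with uniform constants, along a sequence $S\to\infty$.*

**(W1)** *$\mathbf u'=(\mu\Pi-d)\mathbf u+f\mathbf e+E$, where $\mu+|d|\lesssim S^2$ and*
$$[E]\lesssim[\mathbf u]+S^{-3}[\mathbf u']+S^C\eta(\|\mathbf u\|+\|\mathbf u'\|).$$

**(W2)** $\int_{-1}^1(\|\mathbf u\|+\|\mathbf u'\|)\,d\tau\le e^{CS}$.

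**(W3)** *$\Lambda(\tau)=\int_0^\tau(\mu-d)$ satisfies $C^{-1}S^2\tau^2-C\le\Lambda\le CS^2\tau^2+C$.*

**(W4)** *$f=f^0+f^1$, where $M_0f^0\asymp[f^0]\asymp\delta^2$ and $\int_{-1}^1[f^1]\,d\tau\lesssim\delta^2S^{-2}$, for a number $\delta\ge\exp(-S^{5/4})$.*

*Proof.* Let $\tau_0=S^{-1/8}$. All integrals below are over $[-\tau_0,\tau_0]$. By (W3),
$$e^{-\Lambda}\lesssim1,\qquad \Gamma:=\int e^{-\Lambda}\gtrsim S^{-1},\qquad\Lambda(\pm\tau_0)\gtrsim S^{7/4}.$$
So (W4) gives $\int e^{-\Lambda}M_0f\gtrsim\delta^2\Gamma$ and $\int e^{-\Lambda}[f]\lesssim\delta^2\Gamma$. By (W2) and Lemma 6(a), $\sup_\tau[\mathbf u]\le e^{CS}$. Hence $e^{-\Lambda}[\mathbf u]=o(\delta^2\Gamma)$ at $\pm\tau_0$.

The equation gives $[\mathbf u']\lesssim S^2[\mathbf u]+[f]+[E]$. Inserting this in (W1),
$$[E]\lesssim[\mathbf u]+S^{-3}[f]+\mathfrak n,\qquad\text{where}\quad\int\mathfrak n\le e^{CS}2^{-S^{3/2}}=o(\delta^2\Gamma).$$
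Now integrate the equation with the integrating factor $\exp\int_0^\tau d$. Since $[\Pi\mathbf u]=[\mathbf u]$, Gronwall's inequality gives
$$\sup_{|\tau|\le\tau_0}e^{-\Lambda}[\mathbf u]\lesssim \big(e^{-\Lambda}[\mathbf u]\big)\big|_{-\tau_0}+\int e^{-\Lambda}([f]+\mathfrak n)\lesssim\delta^2\Gamma .$$
As $\tau_0\to0$, it follows that $\int e^{-\Lambda}[E]=o(\delta^2\Gamma)$.

Finally, $\Sigma=\sum_iM_0\mathbf u_i$ satisfies
$$(e^{-\Lambda}\Sigma)'=e^{-\Lambda}\Big(M_0f+\sum_iM_0E_i\Big).$$
The left side has integral $o(\delta^2\Gamma)$, while the right side has integral $\gtrsim\delta^2\Gamma$. This is a contradiction. ∎

## 3. Proof of Theorem 1

### 3.1. The system

The fifteen equations are
$$\begin{gathered}\Box a_0=\Box b=\Box g=\Box h=\Box n=0,\qquad \Box a_{j+1}=2\dot a_j^2\quad(0\le j\le3),\\ \Box v=2\dot a_0\dot y,\qquad \Box w=2\dot b\dot y,\\ \Box z=2(\dot a_0\dot w-\dot b\dot v),\qquad \Box y=2\dot a_4\dot z+2\dot g\dot h,\end{gathered}\tag{6}$$
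together with (4), where $\mathcal E=|\partial y|^2+|\partial v|^2+|\partial w|^2+|\partial z|^2$.

Use capital letters for the asymptotic variables. Those of $a_0,b,g,h,n,m$ are constant in $s$. The others satisfy
$$\begin{gathered}\partial_sA_{j+1}=A_j^2,\quad \partial_sV=A_0Y,\quad \partial_sW=BY,\quad \partial_sZ=A_0W-BV,\\ \partial_sY=A_4Z+GH,\qquad \partial_sP=M^2+Y^2+V^2+W^2+Z^2 .\end{gathered}$$
The quantity $A_0W-BV$ is conserved. So we can integrate successively for $A_1,\dots,A_4,Z,Y,V,W,P$, and each is a polynomial in $s$ and the initial values. This proves part 1.

### 3.2. The data

Take $a_0$ and $n$ as in Section 2. Let $b=\varepsilon\phi_{F_b}$, where $F_b$ is supported in $[-5,11]$ and $F_b'(q)=q$ on $[0,1]$. Then
$$r\dot a_0=\varepsilon,\qquad r\dot b=\varepsilon q\qquad(0\le q\le1,\ \rho\ge6).\tag{7}$$

Choose integers $\ell_k$ such that $S_k=\log\ell_k$ satisfies $S_1\ge2$ and $S_{k+1}\ge S_k^2$. Fix a real nonzero $\chi\in C_c^\infty((1,2))$, and put
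$$\lambda_k=S_k^9,\qquad\delta_k=\exp(-S_k^{5/4}),\qquad F_k(q)=\delta_k\ell_k^{-3}\chi(\lambda_kq)\sin(\ell_k^3q).$$
The $F_k$ have disjoint supports in $(0,1)$. Let $F_g=\sum_kF_k$ and $g=\varepsilon\phi_{F_g}$.

Let $\mathcal Y_k$ be a real, $L^2$-normalized spherical harmonic of degree $\ell_k$. Let $h$ be the free wave with the same Cauchy data as
$$\varepsilon r^{-1}\sum_kF_k(t-r)\,\mathcal Y_k(\omega).$$
Both series converge in $C^\infty$, because $\delta_k$ decays faster than every power of $\ell_k$.

The other ten unknowns have zero data. The data therefore have the form $\varepsilon(f_0,f_1)$ with fixed $f_0,f_1\in C_c^\infty$.

The subsystem (6) is solved globally by solving linear problems in succession. The $a_j$ are radial, and $y,v,w,z$ vanish for $q\le0$. Suppose that the full system has a global smooth solution. Then (5) holds. We shall verify (W1)–(W4) with $S=S_k$, contradicting Lemma 7.

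### 3.3. The large coefficient

**Lemma 8.** *Let $X_j=r\dot a_j$. For large $\rho$, the function $X_4(\cdot,\rho)$ extends holomorphically to $|q|<2$, where it is $O(\log^{15}\rho)$. Moreover $X_4(0,\rho)=\bar X(\rho)(1+O(\rho^{-1}))$, where*
$$\bar X\asymp\log^{15}\rho,\qquad 0\le\rho\,\partial_\rho\bar X\lesssim\log^{14}\rho .$$

*Proof.* Work in $\{t\ge3,\ q\le2\}$, where $r\ge\rho/2\ge1$. We have $\partial_q\partial_\rho(ra_{j+1})=X_j^2/r$ with zero data. Hence
$$X_{j+1}(q,\rho)=\int_{3-q/2}^{\rho}\frac{X_j(q,\tilde\rho)^2}{\tilde\rho-q/2}\,d\tilde\rho+\frac12\int_{6-2\rho}^{q}\frac{X_j(\tilde q,\rho)^2}{\rho-\tilde q/2}\,d\tilde q.\tag{8}$$
By (3) and induction, $X_j=0$ if $q\le-5$ or $\rho\le5$, and $|X_j|\lesssim(\log\rho)^{2^j-1}$.

For $|q|<2$ and $\rho\ge5$, the first integral can be started at $5$. The second is $\frac12\int_0^q$ plus a function of $\rho$ alone. Since $X_0$ is independent of $q$ here, induction gives a holomorphic extension of each $X_j$ with the same bound.

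Both terms of (8) are nonnegative, and $X_0(0,\rho)=\varepsilon$ for $\rho\ge6$. So induction also gives $X_j(0,\rho)\gtrsim(\log\rho)^{2^j-1}$ for large $\rho$. The function $\bar X(\rho)=\int_5^\rho X_3(0,\tilde\rho)^2\,d\tilde\rho/\tilde\rho$ has the stated properties. ∎

### 3.4. The equations for one harmonic

Fix a large $k$ and drop it from $\ell,S,\lambda,\delta,\mathcal Y$. Let $L=\ell(\ell+1)$. For a field $\phi$ put $\psi_\phi=r\int_{S^2}\phi\,\mathcal Y\,d\omega$. Then
$$2\partial_q\partial_\rho\psi_\phi+Lr^{-2}\psi_\phi=r\int_{S^2}(\Box\phi)\,\mathcal Y\,d\omega.\tag{9}$$

Define functions of $\rho$ by
$$d=\frac{L}{2\lambda\rho},\qquad\mu=\Big(\frac{\varepsilon^2\bar Xd}{\lambda}\Big)^{1/4}.$$
The equality $\mu=d$ means $d^3=\varepsilon^2\bar X/\lambda$, and the right side is $\asymp S^6$ on $[\ell,\ell^2]$. Since $d(\ell)\ge\ell/(2\lambda)$ and $d(\ell^2)\le1/\lambda$, equality holds at some $\rho=T\in(\ell,\ell^2)$.

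Put $\tau=\log(\rho/T)$, so that the $\tau$-derivative is $\rho\partial_\rho$. For $|\tau|\le1$,
$$\mu\asymp d\asymp S^2,\qquad(\log(\mu/d))'=\tfrac34+O(S^{-1}).$$
Thus $(\mu-d)/\tau\asymp S^2$, which gives **(W3)**.

From now on, $Y,V,W,Z$ denote $\partial_q\psi_y,\partial_q\psi_v,\partial_q\psi_w,\partial_q\psi_z$ on the rectangle $0\le q\le1$, $|\tau|\le1$. Then $\psi_y=JY$ and $\partial_t\psi_y=Y+(2\rho)^{-1}JY'$, and likewise for the other three fields. Put
$$D=W-qV,\qquad\nu=\frac\rho r=\Big(1-\frac q{2\rho}\Big)^{-1},\qquad f=\varepsilon\nu\,(\partial_qF_g)\,\partial_t\psi_h .$$
Since $qJV-J(qV)=J^2V$, we have $JW-qJV=JD-J^2V$. Equations (6), (7) and (9) now give the exact system
$$\begin{aligned}Y'+\nu^2d\,IY&=\nu X_4\big(Z+\tfrac1{2\rho}JZ'\big)+f,\\ V'+\nu^2d\,IV&=\nu\varepsilon\big(Y+\tfrac1{2\rho}JY'\big),\\ D'+\nu^2d\,ID&=\nu^2\frac d\lambda\,I^2V,\\ Z'+\nu^2d\,IZ&=\nu\varepsilon\big(D+\tfrac1{2\rho}(JD'-J^2V')\big).\end{aligned}\tag{10}$$
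Here $D$ corresponds to the conserved quantity $A_0W-BV$. The right side of the third equation comes from the angular Laplacian, and it closes the loop $Y\to V\to D\to Z\to Y$.

Normalize by
$$\mathbf u=\Big(Y,\ \frac\mu\varepsilon V,\ \frac{\mu^2\lambda}{\varepsilon d}D,\ \frac{\bar X}{\mu}Z\Big),\qquad\Pi\mathbf u=(\mathbf u_4,\mathbf u_1,\mathbf u_2,\mathbf u_3).$$
The normalizing factors lie between $S^{-C}$ and $S^C$ and have bounded logarithmic derivatives.

If in (10) we replace $\nu$ and $I$ by $1$, replace $X_4$ by $\bar X$, and omit the terms with $\frac1{2\rho}$ and the derivatives of the normalizing factors, we get exactly $\mathbf u'=(\mu\Pi-d)\mathbf u+f\mathbf e$. The error $E$ therefore has three parts.

- The derivatives of the normalizing factors contribute $O([\mathbf u])$.
- The functions $\nu$, $\nu^2$ and $\nu X_4/\bar X$ are holomorphic and bounded on $|q|<2$, and equal $1+O(1/T)$ at $q=0$. Since $\mu+d\lesssim S^2$, Lemma 6 bounds the effect of the replacements by $C[\mathbf u]+S^C\eta\|\mathbf u\|$.
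- By Lemma 6, the terms with $\frac1{2\rho}$ contribute at most $S^CT^{-1}([\mathbf u]+[\mathbf u'])+S^C\eta(\|\mathbf u\|+\|\mathbf u'\|)$.

Since $T\ge e^S$, this proves **(W1)**.

The rectangle lies in the region of integration in (5). So the first derivatives of $r^{-1}\psi_\phi$, for $\phi=y,v,w,z$, are bounded in $L^2$ by a power of $T$. These functions vanish at $q=0$, so the same holds for $\psi_\phi$ and $\partial\psi_\phi$. Equation (9) and conservation of the energy of $h$ then give such a bound for $Y',V',W',Z'$. Since $T\le e^{2S}$, this proves **(W2)**.

### 3.5. The source

Write $\psi_h=\varepsilon(F_k(q)+\psi^1)$. The function $r^{-1}\psi^1\mathcal Y$ has zero data, and
$$\Box(r^{-1}\psi^1\mathcal Y)=-Lr^{-3}F_k\mathcal Y .$$
The right side has $L^2(\mathbb R^3)$ norm $O(\delta\ell^{-1}t^{-2})$. The energy inequality gives $\|\partial_t\psi^1(t)\|_{L^2(dr)}\lesssim\delta/\ell$. Since $dq\,d\tau=\rho^{-1}dt\,dr$, the Cauchy–Schwarz inequality gives $\int_{-1}^1\|\partial_t\psi^1\|\,d\tau\lesssim\delta/\ell$.

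Because the $F_j$ have disjoint supports, $f=f^0+f^1$ with
$$f^0=\varepsilon^2\nu(\partial_qF_k)^2,\qquad f^1=\varepsilon^2\nu(\partial_qF_g)\,\partial_t\psi^1 .$$
The function $f^0$ is nonnegative and supported in $1\le\lambda q\le2$, and $\lambda\int(\partial_qF_k)^2dq\asymp\delta^2$. Hence $M_0f^0\asymp[f^0]\asymp\delta^2$.

Next, $e^{-\lambda q/2}|\partial_qF_g|\lesssim\delta$. Indeed, $|\partial_qF_j|\lesssim\delta$ for $j\ge k$, while $\lambda q\ge S^{9/2}$ on the support of $F_j$ for $j<k$. Lemma 6(a) now gives $\int_{-1}^1[f^1]\,d\tau\lesssim\lambda\delta^2/\ell$.

This proves **(W4)** and contradicts Lemma 7. Theorem 1 follows. ∎

**Remark.** Deleting the null form $Q_0(n,p)$ from (4) leaves the asymptotic system unchanged, but makes every smooth solution global. So small-data global existence is not determined by the asymptotic system.

## 4. Proof of Theorem 3

Here a field is alternately damped and amplified. In the asymptotic system the damping always compensates for the amplification. A null form then supplies a small source between the two phases.

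### 4.1. The system

Let $\zeta_0,\zeta_1,\zeta_2$ be complex, each counted as two real unknowns, and put $\zeta_{-1}=0$. Take
$$\begin{gathered}\Box a_0=\Box n=\Box g=0,\qquad\Box\zeta_j=2\dot a_0(i\dot\zeta_j+\dot\zeta_{j-1}),\qquad\Box b=2(\dot a_0^2+|\dot\zeta_0|^2),\\ \Box y=-2(\dot b+\operatorname{Re}\dot\zeta_2)\dot y-2Q_0(n,g),\end{gathered}$$
together with (4), where $\mathcal E=|\partial y|^2$.

In the asymptotic system, $A=A_0$ is constant. With a superscript $0$ for initial values,
$$Z_2=\big(Z_2^0+AsZ_1^0+\tfrac12A^2s^2Z_0^0\big)e^{iAs},\qquad B=B^0+(A^2+|Z_0^0|^2)s,$$
and $Y=Y^0\exp\big(-\int_0^s(B+\operatorname{Re}Z_2)\big)$.

Integration by parts gives $\big|\int_0^s(A\sigma)^je^{iA\sigma}d\sigma\big|\le2|A|^{j-1}s^j$ for $j\ge1$. Hence, for initial value $X$,
$$\int_0^s(B+\operatorname{Re}Z_2)\ge\tfrac12(|A|-|Z_0^0|)^2s^2-4|X|s\ge-4|X|s .$$
All derivatives of this integral grow at most polynomially in $s$, and $P$ is obtained by integrating $M^2+Y^2$. So every derivative of the flow is bounded by a polynomial times $e^{8|X|s}$. This gives the weak null condition and, by homogeneity, the bound on $D\Phi_s$.

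### 4.2. The data and the background

Take $a_0$ and $n$ as in Section 2, and give $\zeta_0$ the same data as $a_0$. Let $g=\varepsilon\phi_F$, where $F$ is Gevrey, is supported in $[0,2]$, and satisfies $\partial_qF=\exp(-q^{-1/8})$ on $(0,1]$. All other data vanish. The data are radial and constant near the origin, and they are Gevrey. As before, the equations other than (4) are globally solvable, and $y=0$ for $q\le0$.

**Lemma 9.** *Let $\varepsilon>0$ be small, and put $\Xi=r(\dot b+\operatorname{Re}\dot\zeta_2)$. For large $\rho$, the function $\Xi(\cdot,\rho)$ extends holomorphically to $|q|<2$, where it is $O(\log^2\rho)$. For some complex $\beta\ne0$,*
$$\Xi(0,\rho)=\operatorname{Re}(\beta\rho^{i\varepsilon})\log^2\rho+O(\log\rho).$$

*Proof.* In this proof the constants are uniform in $\varepsilon\le1$. Put $P_j=\partial_q(r\zeta_j)$, $N_j=\frac12\partial_\rho(r\zeta_j)$ and $Z_j=P_j+N_j=r\dot\zeta_j$. Then
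$$\partial_\rho P_j=2\partial_qN_j=r^{-1}X_0(iZ_j+Z_{j-1}).$$
By (3), $\zeta_0=a_0$ and $\zeta_1=\zeta_2=0$ for $\rho\le5$, $q\le2$. For $|q|<2$ and $\rho\ge5$ we thus have a linear Goursat problem, with data on $q=0$ and the constant data $(P_0,P_1,P_2)=(\varepsilon,0,0)$ on $\rho=5$. Its coefficients are holomorphic in $q$, so Picard iteration gives a holomorphic extension.

Let $p_j(\rho)$ be the supremum of $|P_0|+\dots+|P_j|$ over $q\in[-5,2]\cup\{|q|<2\}$. Gronwall's inequality on the bounded region $\rho\le6$ gives $p_j(6)\lesssim\varepsilon$ and $P_0(0,6)=\varepsilon+O(\varepsilon^2)$.

For $\rho\ge6$ we have $N_j=0$ at $q=-5$, so integration in $q$ gives $|N_j|\lesssim\varepsilon p_j/\rho$. Therefore
$$\rho\,\partial_\rho P_j=X_0(iP_j+P_{j-1})+O(\varepsilon p_j/\rho).$$
Here $X_0$ is real, and equals $\varepsilon$ on the disc. Gronwall's inequality gives $p_j\lesssim\varepsilon\log^j\rho$.

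At $q=0$ it follows that $\rho^{-i\varepsilon}P_0=\beta_0+O(1/\rho)$, with $\beta_0=\varepsilon+O(\varepsilon^2)\ne0$. Two more integrations give
$$\rho^{-i\varepsilon}P_2=\tfrac12\varepsilon^2\beta_0\log^2\rho+O(\log\rho).$$

The conjugate of $Z_j$ extends holomorphically as $\overline{Z_j(\bar q,\rho)}$. Finally, (8) with $X_j^2$ replaced by $X_0^2+|Z_0|^2$ shows that $r\dot b$ extends holomorphically and is $O(\log\rho)$. ∎

### 4.3. Blow-up

Suppose that the solution is global. Let $T\to\infty$ through values with $\beta T^{i\varepsilon}=i|\beta|$. Put $S=\log T$, $\tau=\log(\rho/T)$ and $Y=\partial_q(ry)$. For $0\le q\le1$ and $|\tau|\le1$,
$$Y'=-\nu\,\Xi\big(Y+\tfrac1{2\rho}JY'\big)+f,\qquad f=\frac{\varepsilon^2\nu}{r}\Big(\partial_qF+\frac Fr\Big)\asymp T^{-1}e^{-q^{-1/8}} .$$

Apply Lemma 7 with $\mathbf u=Y$, $\mu=0$ and $d=\Xi(0,\rho)$. Lemmas 6 and 9 give (W1), and (5) gives (W2), as in §3.4. Since $-d=|\beta|S^2\sin(\varepsilon\tau)+O(S)$, (W3) holds.

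For (W4), take $f^1=0$ and
$$\delta^2=T^{-1}\lambda\int_0^1e^{-\lambda q-q^{-1/8}}dq .$$
Then $M_0f\asymp\delta^2$, and the interval $[S^{-8},2S^{-8}]$ shows that $\delta^2\ge e^{-CS}$. In Lemma 6(a), the factor $e^{\theta\lambda q}$ is at most $e$ where $\lambda q\le S^2$, and the remaining region contributes $O(e^{-S^2/2})$. Hence $[f]\lesssim\delta^2$. This contradicts Lemma 7. ∎

## 5. Tools for the positive results

From now on constants are independent of $\varepsilon$. By scaling and translation, we may pose the data at $t=2$ with support in $|x|\le1$. This does not change $Q$. The solution is then supported in $q\ge1$.

**Lemma 10.** *Assume (R), and let $\alpha>0$ be small. Suppose that on $[0,s_*]$,*
$$\partial_sU=\mathcal B_\omega(U)+f,\qquad|U(0)|\le\alpha,\qquad|f|\le\alpha e^{-s/4}.$$
*Let $M$ solve $\partial_sM=D\mathcal B_\omega(U)M$ with $M(0)=\mathrm{Id}$. Then, uniformly in $\omega$ and $s_*$,*
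$$|U|\lesssim\alpha e^{C\alpha s},\qquad|M|+|M^{-1}|\lesssim e^{C\alpha s}.$$
*If the flow is bounded, then $|U|\lesssim\alpha$.*

*Proof.* Write $U(s)=\Phi_s(P(s))$, so that $\partial_sP=D\Phi_s(P)^{-1}f$. As long as $K|P|\le\frac18$, we have $|\partial_sP|\le K\alpha e^{-s/8}$, and hence $|P|\le(1+8K)\alpha$. For small $\alpha$ this holds on all of $[0,s_*]$ by continuity. Since $\Phi_s(0)=0$, both bounds on $U$ follow.

Put $P_*=P(s_*)$, $U_*=\Phi_s(P_*)$ and $M_*=D\Phi_s(P_*)$. Then $|P-P_*|\lesssim\alpha e^{-s/8}$, so $|U-U_*|\lesssim\alpha e^{(C\alpha-1/8)s}$. The matrix $R=M_*^{-1}M$ solves
$$\partial_sR=M_*^{-1}\big(D\mathcal B_\omega(U)-D\mathcal B_\omega(U_*)\big)M_*\,R .$$
By (R), the coefficient is $O(\alpha e^{-s/16})$. So $R$ and $R^{-1}$ are bounded. ∎

**Equations along rays.** For a function $\phi$ put $U[\phi]=\frac12(\partial_t-\partial_r)(r\phi)$. The region $t/2\le r\le t-1$ is covered by rays on which $q$ and $\omega$ are constant. Parametrize each by $s=\log(r/q)\ge0$; it starts at $t=2q\ge2$. In this region
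$$\begin{gathered}\partial_sU[\phi]=\tfrac12r^2\Box\phi+\tfrac12\Delta_\omega\phi,\\ |r\partial\phi-\hat\omega U[\phi]|\lesssim|\phi|+\sum|\Omega_{\alpha\beta}\phi|+q|\partial\phi|,\end{gathered}\tag{11}$$
where the $\Omega_{\alpha\beta}$ are the rotations and the boosts $\Omega_{0a}=x_a\partial_t+t\partial_a$. The inequality follows from $t(\partial_t+\partial_r)=\omega^a\Omega_{0a}+q\partial_t$.

**Commutation.** Let $Z$ range over $\partial_\alpha$, $\Omega_{\alpha\beta}$ and the scaling field, and let $Z^I$ be a word in these fields. We have $\Box Z=(Z+c_Z)\Box$ with $c_Z\in\{0,2\}$. For every bilinear $Q$ with constant coefficients,
$$(Z+c_Z)Q(\partial\phi,\partial\psi)=Q(\partial Z\phi,\partial\psi)+Q(\partial\phi,\partial Z\psi)+Q_Z(\partial\phi,\partial\psi),$$
where $Q_Z$ has constant coefficients and $|Q_Z|\le C_*|Q|$. So for a solution of (1) and $|I|=k\ge1$,
$$\Box Z^Iu=2Q(\partial u,\partial Z^Iu)+R_I .\tag{12}$$
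The terms of $R_I$ have types $(i,j,l)$ with $i+j+l=k$ and $i\le j<k$. There are at most $2\,k!/(i!\,j!\,l!)$ terms of each type. Each is $O(C_*^l|\partial Z^{I_1}u||\partial Z^{I_2}u|)$ with $|I_1|=i$ and $|I_2|=j$.

We write $U=U[u]$ and $U_I=U[Z^Iu]$.

## 6. Proof of Theorem 2

The estimate along rays loses four derivatives. In a Gevrey class this costs only a power of the order $k$, which is affordable when $k\le t^\delta$ for a small $\delta$. When $k\ge t^\delta$, the plain energy inequality suffices.

We may assume that the Gevrey exponent is $\kappa\ge2$. Put
$$e_k(t)=\max_{|I|\le k}\|\partial Z^Iu(t)\|_{L^2},\qquad m_k=H^k(k!)^\kappa .$$
For $H\ge C_*$ and every type $(i,j,l)$,
$$\frac{k!}{i!\,j!\,l!}\,C_*^l\,m_im_j\le\frac{2^{-i}}{l!}\,m_k,\tag{13}$$
because the multinomial coefficient is at least $\binom{i+j}{i}\ge2^i$.

**Initial bounds.** We claim that $e_k(2)\le H\varepsilon m_k$ for all $k$ and all $\varepsilon\le1$, if $H$ is large.

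The vector $\partial u$ solves a first-order system with constant coefficients and a quadratic right side. Induction on $j$ gives, at $t=2$,
$$|\partial_t^j\partial_x^\beta\partial u|\le\varepsilon C_1^{|\beta|+1}C_2^j\,((j+|\beta|)!)^\kappa .$$
The inductive step uses Leibniz's rule and $\sum_i\binom ki(i!\,(k-i)!)^\kappa\le((k+1)!)^\kappa$.

The fields $Z$ have affine coefficients. So for $|I|=k$, on the support of the data,
$$|\partial Z^Iu|\le C^{k+1}\sum_{j\le k}k^{k-j}\max_{|\alpha|=j}|\partial^\alpha\partial u| .$$
Since $k^{k-j}\le e^kk!/j!$, the claim follows.

**The bootstrap.** Let $\gamma=1/50$ and $\delta=\gamma/(8\kappa)$. Fix $T$ below the lifespan and an integer $k_*\ge T^\delta+8$. Assume that on some interval $[2,T']\subset[2,T]$,
$$e_k(t)\le4H\varepsilon\,t^{\gamma(k+1)}m_k\qquad(0\le k\le k_*).\tag{14}$$
All constants below are independent of $k$, $k_*$ and $T$.

The Klainerman–Sobolev inequality [H] gives $tq^{1/2}|\phi|\lesssim\sum_{|I|\le2}\|Z^I\phi(t)\|_{L^2}$. Apply it to $\partial Z^Iu$. Integrating radially from $q=1$ also gives $|Z^Iu|\lesssim t^{-1}q^{1/2}e_{|I|+2}$. With (11) we obtain, for $|I|=k$,
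$$\begin{gathered}t|\partial Z^Iu|+|U_I|\lesssim q^{-1/2}e_{k+2},\\ |r\partial Z^Iu-\hat\omega U_I|+|\Delta_\omega Z^Iu|\lesssim t^{-1}q^{1/2}e_{k+4}\qquad(r\ge t/2).\end{gathered}\tag{15}$$

**Step 1: order zero.** Along a ray, $\partial_sU=\mathcal B_\omega(U)+f$. By (14) and (15), $|U(0)|\lesssim\varepsilon q^{-1/3}$ and
$$|f|\lesssim\varepsilon q^{1/2}t^{-1+8\gamma}\lesssim\varepsilon q^{-1/3}e^{-s/4}.$$
Apply Lemma 10 with $\alpha=C\varepsilon q^{-1/3}$. For small $\varepsilon$ we get
$$t|\partial u|\lesssim\varepsilon q^{-1/3}t^\delta,\qquad|M|+|M^{-1}|\lesssim t^\delta .\tag{16}$$
For $r\le t/2$ the first bound follows directly from (15).

**Step 2: pointwise bounds of higher order.** Put $w_k(t)=t^{\gamma(k-1/2)}k^{4\kappa}m_k$. We show by induction on $k$ that, for a constant $A\ge1$,
$$t|\partial Z^Iu|\le A\varepsilon w_k\qquad(1\le|I|=k\le k_*-4).\tag{17}$$

By (14), $e_{k+4}\lesssim\varepsilon t^{6\gamma}w_k$. So for $r\le t/2$, and in particular at the start of each ray, (15) gives
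$$t|\partial Z^Iu|+|U_I|\lesssim\varepsilon t^{-\gamma/4}w_k .$$
Along a ray, (11), (12) and (15) give
$$\partial_sU_I=D\mathcal B_\omega(U)U_I+\tfrac12r^2R_I+O(\varepsilon t^{-1/2+11\gamma}w_k).$$

For a term of type $(i,j,l)$, the inductive hypothesis and (16) give
$$t^2|\partial Z^{I_1}u||\partial Z^{I_2}u|\lesssim A^2\varepsilon^2t^{\gamma(k-3/4)}(1+i)^{4\kappa}k^{4\kappa}m_im_j .$$
Indeed, the power of $t$ is at most $\gamma(k-1)$ if $j\ge1$, and it is $2\delta\le\gamma/4$ if $i=j=0$. Summing with (13) gives $r^2|R_I|\lesssim A^2\varepsilon^2t^{-\gamma/4}w_k$.

The function $t^{-\gamma/4}w_k$ is a multiple of a power of $t$ with exponent at least $\gamma/4$, and $ds\le2\,dt/t$. So Duhamel's formula and (16) give
$$|U_I|\lesssim(\varepsilon+A^2\varepsilon^2)\,t^{2\delta-\gamma/4}w_k .$$
By (15), $t|\partial Z^Iu|\le C(\varepsilon+A^2\varepsilon^2)w_k$, with $C\ge1$ independent of $A$ and $k$. Taking $A=2C$ and $\varepsilon\le A^{-2}$ proves (17).

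**Step 3: energy.** We claim that for $|I|=k\le k_*$,
$$\|\Box Z^Iu\|_{L^2}\lesssim\varepsilon^2(k+1)\,t^{\gamma(k+1)-1}m_k .\tag{18}$$
For $k=0$ this follows from (16), because $q^{-4/3}$ is integrable on $[1,\infty)$.

Let $k\ge1$. In each term of $R_I$, bound the factor of order $i\le k/2\le k_*-4$ pointwise by (16) or (17), and the other factor in $L^2$ by (14). Summing with (13) gives $\|R_I\|_{L^2}\lesssim\varepsilon^2t^{\gamma(k+1)-1}m_k$.

For the remaining term $Q(\partial u,\partial Z^Iu)$ there are two cases.

- If $k\ge t^\delta$, then (16) bounds its $L^2$ norm by $C\varepsilon t^{\delta-1}e_k\le C\varepsilon kt^{-1}e_k$.
- If $k<t^\delta$, then $k\le k_*-4$ and $k^{4\kappa}\le t^{\gamma/2}$. So (17) bounds its $L^2$ norm by $Ce_0\,\varepsilon t^{-1}w_k\lesssim\varepsilon^2t^{\gamma(k+1)-1}m_k$.

This proves (18). The energy inequality now gives $e_k(t)\le(H\varepsilon+C\varepsilon^2)t^{\gamma(k+1)}m_k$, which improves (14) for small $\varepsilon$.

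Only finitely many norms occur in (14), so by continuity it holds on $[2,T]$. The smallness of $\varepsilon$ does not depend on $T$. Hence (16) holds throughout the lifespan, and the solution is global. ∎

## 7. Proof of Theorem 4

We use the hyperboloidal foliation of [LM], and omit the scaling field from the $Z$. On $\mathcal H_\tau=\{t^2-r^2=\tau^2\}$ put
$$E_c(\tau,\phi)=\int_{\mathcal H_\tau}\Big(\sum_a(t^{-1}\Omega_{0a}\phi)^2+(\tau/t)^2\dot\phi^2+c^2\phi^2\Big)dx .$$
This controls $\|(\tau/t)\partial\phi\|_{L^2(\mathcal H_\tau)}^2$. For $\phi$ supported in $q\ge1$, we use the following two estimates [LM, §§2.1 and 5.2]:
$$\begin{gathered}E_c(\tau,\phi)^{1/2}\le E_c(2,\phi)^{1/2}+\int_2^\tau\|(\Box+c^2)\phi\|_{L^2(\mathcal H_\sigma)}\,d\sigma,\\ t^{1/2}\tau|\partial\phi|+c\,t^{3/2}|\phi|\lesssim\sum_{|I|\le2}E_c(\tau,Z^I\phi)^{1/2}.\end{gathered}$$

Let $\mathbf w=(\partial u,v,\partial v)$. Let $e_k(\tau)$ be the sum of $E_0(\tau,Z^Iu)^{1/2}$ and the $E_{c_j}(\tau,Z^Iv_j)^{1/2}$ over $|I|\le k$. By the local theory [LM, Chapter 11], the solution reaches $\mathcal H_2$ with $e_8(2)\le C_0\varepsilon$, and it continues as long as $e_8$ stays bounded.

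Assume that $e_8(\tau)\le2C_0\varepsilon\tau^\gamma$, with $\gamma=1/50$. On the support we have $qt\le\tau^2\le t^2$. So for $|I|\le4$, the bounds (15) hold with $e_{k+2}$ and $e_{k+4}$ replaced by $\varepsilon t^\gamma$. Also
$$|Z^Iv|+|Z^I\partial v|\lesssim\varepsilon t^{-3/2+\gamma},\qquad r^2|Z^I\mathcal F|\lesssim\varepsilon^2t^{-1/2+2\gamma}.$$
Between $t=2$ and $\mathcal H_2$ these bounds follow from the local theory. Along the rays we therefore have
$$\partial_sU=\mathcal B_\omega(U)+O(\varepsilon t^{-1/4}),\qquad\partial_sU_I=D\mathcal B_\omega(U)U_I+\tfrac12r^2R_I+O(\varepsilon t^{-1/4})$$
for $1\le|I|\le4$, with initial values $O(\varepsilon)$.

Since the flow is bounded, Lemma 10 gives $|U|\lesssim\varepsilon$. The second equation then has coefficient $O(\varepsilon)$, and $R_I$ contains only factors of lower order. Induction on $|I|$, Gronwall's inequality and $\varepsilon\log t\le t^\varepsilon$ give
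$$t|\mathbf w|\lesssim\varepsilon,\qquad t|Z^I\mathbf w|\lesssim\varepsilon t^{C\varepsilon}\quad(|I|\le4).\tag{19}$$
For $r\le t/2$, and for the components $v$ and $\partial v$, this follows directly from the preceding bounds.

For $|I|\le8$, the commuted right sides are sums of products $Z^{I_1}\mathbf w\,Z^{I_2}\mathbf w$ with $|I_1|+|I_2|=|I|$ and $|I_1|\le4$. Each has norm in $L^2(\mathcal H_\tau)$ at most $C\tau^{-1}\sup(t|Z^{I_1}\mathbf w|)\,e_{|I_2|}$. Since $t\le\tau^2$, we get, with $e_{-1}=0$,
$$e_k(\tau)\le C_0\varepsilon+C\varepsilon\int_2^\tau\big(e_k+\sigma^{C\varepsilon}e_{k-1}\big)\frac{d\sigma}\sigma\qquad(0\le k\le8).$$
Induction on $k$ and Gronwall's inequality give $e_8(\tau)\le C_0\varepsilon\,\tau^{C\varepsilon}$. For small $\varepsilon$ this improves the assumption. Hence the solution is global and satisfies (19). ∎
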